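# Non minimal Yang-Mills connections on all four-manifolds via gluing at zeros of the curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for a generic smooth metric on any closed oriented 4-manifold, every $SU(2)$-bundle carries infinitely many irreducible non minimal Yang-Mills connections. Their energies and Morse indices are unbounded, and along a sequence of energies their number exceeds any prescribed function. No symmetry is used. The connections are obtained by gluing instantons of both orientations near zeros of the curvature, which are created by small changes of the metric.

## 1 Introduction.

In this paper we prove the existence of non minimal critical points of the Yang-Mills functional for generic metrics, with no hypothesis on the 4-manifold or the bundle. The result, proved in section 3.4, is

**Theorem 3.4.2.** *Let $M$ be a closed connected oriented smooth 4-manifold and let $\Theta:(0,\infty)\to\mathbf N$ be any function. There is a residual set of metrics on $M$, in the $C^\infty$-topology, with the following property. For every $SU(2)$-bundle $\eta$ over $M$ and every $\nu\ge1$ there is an $E>\nu$ such that $\eta$ carries more than $\Theta(E)$ gauge inequivalent, irreducible, nondegenerate Yang-Mills connections with energy in $(E-1,E)$ and Morse index at least $\nu$.*

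A connection of positive index is neither self dual nor anti self dual. So for a generic metric every $SU(2)$-bundle has infinitely many non minimal critical values. The theorem makes no claim about an individual metric.

Non minimal solutions on the round 4-sphere were found by Sibner, Sibner and Uhlenbeck [SSU], Sadun and Segert [SS] and Bor [Bo]. Wang [Wan] and Parker [Pa2] found others for special metrics on $S^2\times S^2$, $S^1\times S^3$ and $S^4$. Parker [Pa1] and Råde [Rå] developed a Morse theory for invariant connections, which Gritsch [Gr] applied to a family of 4-manifolds with generic $SU(2)$-invariant metrics. All these constructions use a group of isometries. Taubes [T3] set up a Morse theory without symmetry, but we know of no published existence theorem for irreducible non minimal solutions on a general closed 4-manifold. Theorem 3.4.2 is a counterpart of the theorem of Irie, Marques and Neves [IMN] that a generic metric has infinitely many minimal hypersurfaces.

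A natural approach is to glue small self dual instantons into an anti self dual connection $A$. To leading order an instanton of scale $\lambda$ changes the energy, beyond its own contribution, by $\lambda^2$ times a component of $F_A$ at its centre [T2]. This term obstructs the gluing. Yin [Y] and Gauvrit [Ga] showed that the curvature at the centre must be a symmetric traceless matrix in the gluing frame. Waldron and Yin [WY] found a further obstruction coming from the deformations of $A$. Since the leading term is homogeneous in the scales, the conditions are overdetermined.

Our strategy is as follows. We first construct an instanton whose curvature vanishes along a line up to a high finite order. A $C^k$-small change of the metric then produces as many zeros of the curvature as we like, while the dimension of the moduli space stays fixed. With enough zeros, a convexity argument lets us place self dual instantons whose obstructions cancel. A term of order $\lambda^4\log\lambda$ in the energy makes the resulting solution nondegenerate, so that it persists for an open set of metrics. We also arrange that its self dual curvature has a zero of the same special kind. Repeating the procedure with the opposite orientation, we reach any given Chern class in as many ways as we like.

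The gluing analysis follows Taubes [T1], [T3] and Donaldson and Kronheimer [DK]. Isobe and Marini [IM] used a related finite dimensional reduction for the Dirichlet problem. Prescribing the local behaviour of an instanton by adding many small ones goes back to Donaldson [D]. The idea of splitting one very degenerate object into arbitrarily many nondegenerate ones is taken from Kaloshin's work [K] on periodic orbits.

Section 2 contains the gluing theorem. After three lemmas in section 3.1, we create the zeros in section 3.2, prepare the cancellation in section 3.3 and prove the theorem in section 3.4.

## 2 Gluing instantons into a Yang-Mills connection.

### 2.1 Notation and terminology.

We give $su(2)$ an orthonormal basis with $[e_1,e_2]=e_3$ and its cyclic permutations. Then
$$\mathcal{YM}(A)=\|F_A\|_2^2=2\|F_A^-\|_2^2-16\pi^2c_2(\eta).$$
Forms take values in $\operatorname{ad}\eta$, and *closed* means $d_A$-closed. Thus $A$ is Yang-Mills if and only if $F_A^+$ and $F_A^-$ are closed. In a wedge product without brackets the $su(2)$ factors are contracted. An element of $\Lambda^\pm\otimes\operatorname{ad}\eta$ is a $3\times3$ matrix, so it makes sense to call it invertible. We call $A$ irreducible if $\operatorname{ad}\eta$ has no nonzero parallel section.

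Only the conformal class of the metric matters. A class near that of $g$ is given by a section $\mu$ of $\operatorname{Hom}(\Lambda^-,\Lambda^+)$. Its anti self dual forms are the graph of $\mu$, and its self dual forms are the graph of $\mu^*$. We represent it by the metric with the same volume form as $g$.

Put
$$Q_A(a,\alpha)=\langle d_Aa,d_A\alpha\rangle+\langle d_A^*a,d_A^*\alpha\rangle+\langle F_A,[a\wedge\alpha]\rangle ,$$
and let $H$ be the kernel of $Q_A$. A Yang-Mills connection is *nondegenerate* if $H=0$. A pair $(g,A)$ is *regular* if $A$ is irreducible and of one of two kinds:

* a nondegenerate Yang-Mills connection;
* an anti self dual connection with $d_A^+$ onto. We call this a *regular instanton*. Here $\dim H=8c_2-3(1-b_1+b^+)$.

A *deformation* of a regular pair is a smooth finite dimensional family $(g_p,A_p)$ of regular pairs of the same kind, passing through it at $p=0$. By the implicit function theorem every family of metrics through $g$ comes from a deformation. For a regular instanton the tangent vectors to deformations are the solutions $(\mu,\alpha)$ of $d_A^+\alpha=\mu F_A$. In this case each deformation extends to a family $A_{p,m}$ of $g_p$-instantons, $m\in H$, whose $m$-derivative at the origin is the inclusion of $H$. For pairs of the first kind the variable $m$ is absent.

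### 2.2 The standard instanton.

On $\mathbf R^4$ put $r=|x|$ and $\tau=\log r$. Let $\Omega_1,\Omega_2,\Omega_3$ be orthogonal constant anti self dual forms of norm $\sqrt2$, and put $\sigma_a=r^{-2}\iota_x\Omega_a$. We choose the signs so that $d\sigma_1=-2\sigma_2\wedge\sigma_3$ cyclically. Then $\Omega_1=r^2(d\tau\wedge\sigma_1-\sigma_2\wedge\sigma_3)$. The connection $\sum 2u_a(\tau)\sigma_ae_a$ has
$$F^-=r^{-2}\sum_a(u_a'+2u_a-2u_bu_c)\,\Omega_ae_a,\qquad\{a,b,c\}=\{1,2,3\}.\tag{2.2.1}$$
Taking all $u_a$ equal to $u=\lambda^2/(\lambda^2+r^2)$ gives the self dual instanton $B=B_\lambda$ in singular gauge. At infinity it is asymptotic to $\lambda^2b$, where
$$b=2r^{-2}\sum\sigma_ae_a .$$

Among forms with $a\in L^4$ and $\nabla_Ba\in L^2$, the kernel of $Q_B$ is the tangent space of the framed moduli space (see [AHS], [DK]). It has the basis
$$\iota_{\lambda\partial_j}F_B,\qquad \lambda\partial_\lambda B,\qquad d_B((1-u)e_a).$$
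These eight *zero modes* are coclosed and of size $O(\lambda^2(\lambda+r)^{-3})$.

An oriented orthonormal frame of $T_xM$ and a frame of $\eta_x$ determine $R=\sum\Omega_a\otimes e_a$. The pairs $y=(x,R)$ form a bundle $Y\to M$ with fibre $SO(3)$. For a 2-form $\beta$ put
$$\beta(y)=\tfrac12\langle R,\beta(x)\rangle .$$
This is the trace of the matrix of $\beta^-(x)$ in these frames. The positive hull of $SO(3)$ is the space of all $3\times3$ matrices, because $SO(3)$ spans it and the four diagonal rotations add up to zero.

For a smooth 2-form $\beta$ and a smooth 1-form $\alpha$, Stokes' theorem gives
$$\lim_{\delta\to0}\int_{r=\delta}\beta\wedge b=-4\pi^2\beta(y),\qquad \lim_{\delta\to0}\int_{r=\delta}db\wedge\alpha=-4\pi^2(d\alpha)(y).\tag{2.2.2}$$

### 2.3 The energy of the approximate solution.

Let $A$ be a Yang-Mills connection for $g$. Let $y_1,\dots,y_N\in Y$ lie over distinct points $x_i$, let $t_i>0$, and put $\lambda_i^2=t_i\lambda^2$. Near $x_i$ we use normal coordinates and radial gauge adapted to $y_i$, so that
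$$g=g_{\rm eucl}+O(r^2),\qquad A=\tfrac12\iota_xF_A(0)+O(r^2).\tag{2.3.1}$$
Let $\chi(r)$ be a fixed cutoff function, equal to 1 near 0 and of small support. Then
$$A'=A+\sum\chi B_{\lambda_i}$$
is a Lipschitz connection on a bundle $\eta'$ with $c_2(\eta')=c_2(\eta)-N$.

The data $(g,A,y,t)$ may depend smoothly on a finite dimensional parameter $q$ near $q^0$. We then pull back by bundle automorphisms, equal to the identity outside small disjoint balls about the $x_i$, so that the coordinates and gauges do not depend on $q$. The remainders in (2.3.1) keep their order when differentiated in $q$, and $t_i\partial_{t_i}=\frac12\lambda_i\partial_{\lambda_i}$. *Consequently all estimates of this section also hold for the $q$-derivatives of any fixed order.*

We use the norm $\|a\|^2=\|\nabla_{A'}a\|_2^2+\|a\|_2^2$, taken at $q^0$. By Kato's inequality it controls $\|a\|_4$ uniformly in $\lambda$. The gauge fixed functional
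$$\mathcal E(a)=\mathcal{YM}(A'+a)+\|d_{A'}^*a\|_2^2$$
is a quartic polynomial whose coefficients are uniformly bounded in this norm.

We correct $A'$ in each neck. Consider one point and write $\lambda$ for $\lambda_i$. Let $w$ be a 1-form on $\mathbf R^4\setminus0$ with coefficients homogeneous of degree $-1$. Put
$$a_0=\lambda^2\chi(r)\chi'(r/\lambda)\,w,$$
where $\chi'$ is a cutoff function which is 0 on $[0,1]$ and 1 on $[2,\infty)$. Write $F^-_{A'+a_0}=F_A^-+U$. Since $B$ is self dual for the Euclidean metric, (2.3.1) gives
$$|U|+r|\nabla U|\le C\lambda^2(\lambda+r)^{-2}.$$
For $r\ge2\lambda$ we expand in powers of $\lambda^2$:
$$\begin{gathered}U=\lambda^2U_1+\lambda^4U_2+O(\lambda^6r^{-6}),\\ U_1=d_A^-(\chi(b+w))=V+d^-w+O(r^{-1}),\qquad U_2=V'+[b\wedge w]^-+O(r^{-3}).\end{gathered}\tag{2.3.2}$$
These expansions may be differentiated. The forms $V$ and $V'$ are homogeneous of degrees $-2$ and $-4$. They depend linearly on $F_A(0)$ and the Riemann tensor at 0.

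We choose $w$ to be the stationary point of
$$\mathcal J(w)=\int_{S^3}2|V+d^-w|^2+|d^*w|^2+4\langle F_A^-(0),V'+[b\wedge w]\rangle .$$
If $b^*$ denotes the adjoint of $[b\wedge\cdot\,]$, the Euler-Lagrange equation is
$$2d^*(V+d^-w)+dd^*w+2b^*F_A^-(0)=0.\tag{2.3.3}$$
This prescribes $\Delta w$. It has a unique solution, because $\Delta$ is an isomorphism from homogeneous functions of degree $-1$ to those of degree $-3$.

If $F_A^-(0)=0$, then (2.3.3) shows that $V+d^-w$ and $d^*w$ are harmonic, hence constant multiples of $r^{-2}$. The first term of (2.3.3) is then tangential and the second radial. Therefore
$$V+d^-w=0\quad\text{and}\quad d^*w=0\qquad\text{if }F_A^-(0)=0.\tag{2.3.4}$$

From now on $a_0$ is the sum of the corrections at all $N$ points. We define two smooth functions on $Y$ and a small number by
$$f(y)=F_A(y),\qquad\kappa(y)=-\mathcal J(w)/16\pi^2,\qquad\varepsilon=\lambda^2\log(1/\lambda).$$

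**Lemma 2.3.5.** *We have $\|a_0\|=O(\lambda^2|\log\lambda|^{1/2})$ and $\|d\mathcal E(a_0)\|=O(\lambda^2)$. Moreover*
$$\mathcal E(a_0)=\mathcal{YM}(A)+16\pi^2N-16\pi^2\lambda^2\Big(\sum t_if(y_i)+\varepsilon\sum t_i^2\kappa(y_i)+O(\lambda^2)\Big).$$
*If $A$ is flat then $\|F^-_{A'+a_0}\|_2=O(\lambda^2)$.*

*Proof.* We again treat one point. The first estimate is immediate. Since $d_A^*F_A^-=0$, half the gradient of $\mathcal E$ at $a_0$ is
$$2d^*_{A'+a_0}U+2(\chi B+a_0)^*F_A^-+d_{A'}d_{A'}^*a_0 .$$
This is $O(r^{-1})$ for $r\le2\lambda$. For $r\geq2\lambda$ the term of order $\lambda^2r^{-3}$ vanishes by (2.3.3), leaving $O(\lambda^2r^{-2}+\lambda^4r^{-5})$. So the $L^{4/3}$-norm of the gradient is $O(\lambda^2)$.

The quantity $\mathcal E(a_0)-\mathcal{YM}(A)-16\pi^2$ equals $4\langle F_A^-,U\rangle+2\|U\|_2^2+\|d_{A'}^*a_0\|_2^2$. By (2.3.2) this is
$$4\lambda^2\langle F_A^-,U_1\rangle+\lambda^4\log(1/\lambda)\,\mathcal J(w)+O(\lambda^4).$$
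As $F_A^-$ is closed, Stokes' theorem and (2.2.2) give $\langle F_A^-,U_1\rangle=-4\pi^2f(y)$. The last assertion follows from (2.3.2) and (2.3.4). ∎

**Lemma 2.3.6.** *Suppose that the matrix $S$ of $F_A^-(x)$ in the frames of $y$ is symmetric and traceless. Then*
$$\kappa(y)=\tfrac32\operatorname{tr}(S^2)+\ell(S),$$
*where the linear form $\ell$ depends only on the Riemann tensor at $x$.*

*Proof.* The number $\kappa$ is a quadratic form in $F_A^-(0)$, $F_A^+(0)$ and the Riemann tensor. By (2.3.4) it vanishes when $F_A^-(0)=0$. It is invariant under $SO(4)$, acting on $su(2)$ so as to fix $b$. Invariance under the subgroup $Sp(1)$ which acts trivially on $\Lambda^-$ excludes a term bilinear in $F_A^-(0)$ and $F_A^+(0)$.

It remains to treat a flat metric with $F_A(0)=\sum s_a\Omega_ae_a$ and $\sum s_a=0$. By uniqueness $w$ is invariant under $Sp(1)$ and the diagonal rotations. Hence $w=\sum2w_a\sigma_ae_a$ with constants $w_a$, and $d^*w=0$. Put $u_a=u+s_ar^2/4+\lambda^2w_a$ in (2.2.1). The $\Omega_ae_a$-components of $V+d^-w$ and of $V'+[b\wedge w]^-$ on $S^3$ are
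$$\tfrac12s_a+2w_a\qquad\text{and}\qquad-\tfrac12s_a-2(w_b+w_c).$$
Therefore
$$\mathcal J(w)=8\pi^2\sum_a\big((\tfrac12s_a+2w_a)^2-s_a^2+4s_aw_a\big).$$
The stationary point is $w_a=-\frac34s_a$, and the stationary value is $-24\pi^2\sum s_a^2$. ∎

### 2.4 Reduction to finite dimensions.

Let $(g,A)$ be a regular pair and fix $y^0$ and $t^0$. Let $(g_p,A_p)$ be a deformation with $g_p=g$ near the gluing points. We apply section 2.3 to $A_{p,m}$, with $q=(p,m,y,t)$ and $q^0=(0,0,y^0,t^0)$. The functions $f$ and $\kappa$ now depend on $(p,m)$ as well. We also fix a point $z$ outside the balls.

**Theorem 2.4.1.** *For $q$ in a fixed neighbourhood of $q^0$ and all small $\lambda$, there are connections $\tilde A_q=A'+a_0+a_1$ and smooth functions $\Psi_\lambda(q)$ with the following properties.*

*(i) We have $\|a_1\|=O(\lambda^2)$, and $a_1\to0$ in $C^\infty$ near $z$. The same holds for the $q$-derivatives of $a_1$.*

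*(ii) In the $C^2$-norm,*
$$\Psi_\lambda=\sum t_if(p,m,y_i)+\varepsilon\sum t_i^2\kappa(p,m,y_i)+O(\lambda^2).$$

*(iii) If $q$ is a critical point of $\Psi_\lambda$ with $p$ held fixed, then $\tilde A_q$ defines an irreducible Yang-Mills connection for $g_p$.*

*(iv) If this critical point is nondegenerate, so is the connection. Its Morse index is at least the number of positive eigenvalues of the Hessian of $\Psi_\lambda$.*

*Proof. Step 1.* We define $\dim H+8N$ linear functionals $v_j$ on 1-forms. The first $\dim H$ are pairings with fixed smooth forms, supported away from $z$ and the balls, which restrict to a basis of $H^*$. The others are pairings with $\lambda^{-2}\chi''(r/\lambda)h$. Here $h$ is one of the zero modes at $x_i$ for $t=t^0$, and $\chi''$ is a nonnegative cutoff function with $\chi''(r/\lambda)$ supported in $r<\lambda_i$. Let $W$ be the common kernel of the $v_j$. It contains $a_0$.

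We claim that $Q_{A'}$, which is half the Hessian of $\mathcal E$ at 0, is uniformly invertible on $W$. It suffices to check this at $q^0$. Otherwise there are $\lambda\to0$ and unit vectors $a\in W$ with $Q_{A'}(a,\cdot)\to0$ on $W$. Take weak limits on $M$ and, after rescaling, on each copy of $\mathbf R^4$. Points have zero capacity, so each limit solves the equation defined by $Q_A$ or $Q_B$ modulo the corresponding $v_j$. It is also annihilated by these $v_j$. They form a basis of the dual of the kernel, so every limit is zero.

Hence $\|a\|_2\to0$. Also $\int|F_{A'}||a|^2\to0$, because $F_B$ has small $L^2$-norm outside a large multiple of its scale. The Weitzenböck formula now gives $Q_{A'}(a,a)\to1$, a contradiction.

By lemma 2.3.5 and the implicit function theorem, $\mathcal E|_W$ has a nondegenerate critical point $a=a_0+a_1$ with $\|a_1\|=O(\lambda^2)$. Its critical value is $\Phi(q)=\mathcal E(a_0)+O(\lambda^4)$. Both estimates hold with $q$-derivatives. Define $\Psi_\lambda$ by
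$$\Phi=\mathcal{YM}(A_{p,m})+16\pi^2N-16\pi^2\lambda^2\Psi_\lambda,$$
noting that $\mathcal{YM}(A_{p,m})$ does not depend on $m$. Together with interior elliptic estimates this proves (i) and (ii).

By elliptic regularity $\tilde A$ is Lipschitz, and smooth away from the $x_i$. With $\xi=d_{A'}^*a$, there are numbers $c_j(q)$ such that
$$d\mathcal{YM}_{\tilde A}(\alpha)+2\langle\xi,d_{A'}^*\alpha\rangle=\sum c_jv_j(\alpha)\quad\text{for all }\alpha.\tag{2.4.2}$$

*Step 2.* Since $A$ is irreducible, a limiting argument as above gives $\|\zeta\|_4\le C\|d_{A'}\zeta\|_2$ for sections $\zeta$ of $\operatorname{ad}\eta'$. As $\|a\|_4\to0$, the connection $\tilde A$ is irreducible and $d_{A'}^*d_{\tilde A}$ is uniformly invertible from $W^{1,2}$ to its dual. If $c=0$, then $\alpha=d_{\tilde A}\xi$ in (2.4.2) gives $\xi=0$. So $\tilde A$ is Yang-Mills, and hence smooth in a suitable gauge. To prove (iii) we show that $d\Phi=\mathsf Mc$ for an invertible matrix $\mathsf M$.

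Let $\partial$ be one of the following $\dim H+8N$ derivatives: a derivative in $m$, a derivative in $t_i$, a rotation of $R_i$, or $\lambda$ times a motion of $x_i$. We may assume that the diffeomorphisms used in section 2.3 depend only on the $x_i$. Put $\delta=\lambda^2|\log\lambda|^{1/2}$. Since $W$ is fixed, we may differentiate $\mathcal E$ with $a$ held fixed. This gives
$$\partial\Phi=d\mathcal{YM}_{\tilde A}(\alpha)+2\langle\xi,\xi'\rangle,\qquad\|\xi'\|_2\le C\|a\|=O(\delta),$$
where $\alpha$ is as follows.

For $m$ and $t_i$ we have $\alpha=\partial A'$. In the other cases the background changes by an infinitesimal automorphism, so $\partial g=L_Xg$ and $\partial A=\iota_XF_A+d_A\zeta$. The invariance of $\mathcal{YM}$ then gives
$$\alpha=d_A\zeta-\iota_X(F_{\tilde A}-F_A).$$
For a rotation $X=0$. For a motion of $x_i$ both $X$ and $\zeta$ carry a factor $\lambda$. We have $\|F_{\tilde A}-F_A-\chi F_B\|_2=O(\delta)$ near $x_i$, and
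$$d_A\zeta-d_{\tilde A}((1-\chi u)\zeta)=-\chi\,d_B((1-u)\zeta(0))+O(\lambda^2(\lambda+r)^{-2}+|a|).$$
So in the $8N$ directions other than $m$, the form $\alpha$ equals $\chi h$ up to a $d_{\tilde A}$-exact form and an error $O(\delta)$ in $L^2$. Here $h$ runs through a basis of the zero modes. By (2.3.1), $\|d_{A'}^*(\chi h)\|_{4/3}=O(\lambda^2)$.

Add a $d_{\tilde A}$-exact form to $\alpha$ to obtain $\hat\alpha$ with $d_{A'}^*\hat\alpha=\xi'$. By gauge invariance and (2.4.2),
$$\partial\Phi=\sum c_jv_j(\hat\alpha).$$
In the $8N$ directions, $\|\hat\alpha-\chi h\|_2=O(\delta)$. In the $m$-directions $\hat\alpha$ is bounded in $L^2$, and it converges weakly to the coclosed representative of $\partial_mA_{p,m}$. The last $8N$ functionals $v_j$ have $L^2$-norm $O(\lambda^{-1})$. So for $q$ near $q^0$ the two diagonal blocks of $\mathsf M=(v_j(\hat\alpha))$ have bounded inverses. The other two blocks are $O(\delta)$ and $O(\lambda^{-1})$. Since $\delta/\lambda\to0$, the matrix $\mathsf M$ is invertible.

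*Step 3.* Let $q_*$ be a nondegenerate critical point, and keep $p$ fixed. The Hessian of $\Phi$ at $q_*$ is $\mathsf M\,dc$, so $dc$ is invertible. The pulled back metrics for nearby $q$ are all isometric. Transporting $\tilde A_{q_*}$ by these isometries gives Yang-Mills connections $C_q$ of constant energy. The difference $\tilde A_q-C_q$ is smooth in $q$ and vanishes at $q_*$.

Let $\alpha$ lie in the kernel of the Hessian of $\mathcal{YM}$ at $\tilde A_{q_*}$. After adding an exact form we may assume $d_{A'}^*\alpha=0$. Differentiate (2.4.2) at $q_*$. The first term gives the Hessian evaluated on $\partial(\tilde A_q-C_q)$ and $\alpha$, which is zero. The second term gives zero since both its factors vanish. Thus $\sum(\partial c_j)v_j(\alpha)=0$ for all $\partial$, and so $\alpha\in W$. As $\alpha$ also lies in the kernel of the Hessian of $\mathcal E$, it is zero.

Finally $\mathcal{YM}(\tilde A_q)\le\Phi(q)$, with equality at $q_*$. Hence the derivative of $\tilde A_q-C_q$ carries a negative subspace for the Hessian of $\Phi$ injectively to one for the Hessian of $\mathcal{YM}$. This proves (iv). ∎

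## 3 Construction of the critical points.

### 3.1 Three lemmas.

Fix a point of $M$ and a sign $\sigma$. Take oriented coordinates $x^0,\dots,x^3$ centred at the point and orthonormal there. Take local frames of $\eta$ and of $\Lambda^\sigma$, the latter standard at the origin. Let $I$ be the ideal $(x^1,x^2,x^3)$ of the $x^0$-axis.

Let $\mathcal P^\sigma_J$ be the space of closed $\sigma$-dual polynomial forms of degree at most $J$ on Euclidean $\mathbf R^4$. Choose a degree preserving linear projection $\pi$ from the $\sigma$-dual polynomial forms onto the closed ones, such that $\pi(I^3)\subset I^3$. For a $\sigma$-dual form $\varphi$, let $\pi_J\varphi\in\mathcal P_J^\sigma$ be the projection of its Taylor polynomial of degree $J$.

A Euclidean $\sigma$-dual form can be written $dx^0\wedge E+\sigma *_3E$. It is closed if and only if
$$\operatorname{div}E=0,\qquad\partial_0E=\sigma\operatorname{curl}E .$$
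Let $P\in\mathcal P_3^\sigma$ be the form whose three $su(2)$-components are given by the gradients of
$$\operatorname{Re}(x^1+ix^2)^4,\qquad\operatorname{Im}(x^1+ix^2)^4,\qquad\operatorname{Re}(x^3+ix^1)^4 .$$
It is independent of $x^0$ and invertible on a dense open set.

Let $J\geq 3$. We say that $\varphi$ has a *zero of type $J$* if, in some such coordinates and frames, its Taylor polynomial of degree $J$ lies in $I^3$ and its cubic term is a nonzero multiple of $P$.

**Lemma 3.1.1.** *Let $\varphi$ be $\sigma$-dual and $d_A$-closed.*

*(i) If $\pi_J\varphi=0$ then $\varphi=O(r^{J+1})$.*

*(ii) If $\pi_J\varphi$ is a nonzero multiple of $P$, then $\varphi$ has a zero of type $J$.*

*(iii) If $F_A^\sigma=0$, then every element of $\mathcal P_J^\sigma$ is $\pi_J$ of a closed $\sigma$-dual formal power series.*

*Proof.* The lowest order term of $\varphi$ is closed in the Euclidean sense. This proves (i), and in (ii) it identifies the terms of degree at most 3.

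Suppose that the terms of degree less than $j\le J$ lie in $I^3$. The equation $d_A\varphi=0$ shows that the term $\varphi_j$ of degree $j$ has $d\varphi_j\in I^2$. Let $E^{(l)}$, for $l\leq2$, be its part of degree $l$ in $(x^1,x^2,x^3)$. For $l\ge2$ solve successively
$$\operatorname{curl}E^{(l+1)}=\sigma\partial_0E^{(l)},\qquad\operatorname{div}E^{(l+1)}=0 .$$
This gives a closed homogeneous $h$ with $\varphi_j-h\in I^3$. Then $h=\pi\varphi_j-\pi(\varphi_j-h)$ lies in $I^3$, and so does $\varphi_j$. This proves (ii).

In (iii) we have $d_Ad_A\varphi=0$ for every $\sigma$-dual $\varphi$. So the lowest order term of $d_A\varphi$ is a closed polynomial 3-form. Such a form is $d$ of a $\sigma$-dual polynomial form, which we may take in $\ker\pi$. Thus the error can be removed degree by degree. ∎

**Lemma 3.1.2.** *Let $A$ be anti self dual on a connected manifold, with $F_A$ invertible somewhere. If $d_A^+a=0$ and $a$ is $d_A$-exact on a nonempty open set, then $a$ is $d_A$-exact.*

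*Proof.* We use the convexity argument of Agmon and Nirenberg, as in [DK, section 4.3]. Consider on a geodesic ball a solution $a$ which vanishes near the centre and has no radial component. In radial gauge $\partial_ra=La$, where $L=\pm*d_A$ is symmetric on each sphere. Put $h=\|a\|_2^2$ and $D=\langle La,a\rangle$, computed on the sphere of radius $r$. Away from the centre,
$$h'=2D+O(h),\qquad D'=2\|La\|_2^2+O(h).$$
Where $h>0$, the Cauchy-Schwarz inequality gives $(D/h)'\ge-C(1+|D/h|)$. So $D/h$ stays bounded above as $r$ decreases, and $h$ cannot reach zero. Hence $a=0$ on the ball.

The radial component can always be removed by subtracting an exact form. So a solution which is exact near the centre of a geodesic ball is exact on the ball. It follows that the given $a$ is locally exact everywhere.

Now let $\zeta$ be a local parallel section, extended by radial parallel transport. The same argument applied to $d_A\zeta$ shows that $\zeta$ continues as a parallel section along any chain of balls. It vanishes where $F_A$ is invertible, so it is zero. Hence the local primitives of $a$ are unique, and they patch together. ∎

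**Lemma 3.1.3.** *Let $C_1,\dots,C_{2d}\subset\mathbf R^d$ each have positive hull $\mathbf R^d$, and let $v\in\mathbf R^d$. We can choose at most one vector from each $C_j$ so that the chosen vectors span $\mathbf R^d$ and $v$ is a combination of them with all coefficients positive.*

*Proof.* Choose a basis with one vector from each of $C_1,\dots,C_d$, and let $v'$ be its sum. Bárány's theorem [Bá] says that a vector lying in the positive hull of each of $d$ subsets of $\mathbf R^d$ lies in the positive hull of $d$ vectors, one from each subset. Apply it to $v-v'$ and $C_{d+1},\dots,C_{2d}$, and discard the vectors with coefficient zero. ∎

### 3.2 Zeros of the curvature.

**Proposition 3.2.1.** *For every metric and every $J\ge3$ there is a regular instanton, on a bundle with $c_2\ge\dim\mathcal P_J^-$, whose curvature has a zero of type $J$.*

*Proof.* We construct a self dual connection with the corresponding properties. The proposition follows by doing this for the opposite orientation.

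Fix a point $o$, and apply section 2.3 to the trivial connection with balls not containing $o$. Let $\mathcal K$ be the space of $su(2)$-valued harmonic anti self dual forms. The operator $(a,c)\mapsto d_{A'}^-a-c$ from $W^{1,2}\oplus\mathcal K$ to $L^2$ has a uniformly bounded right inverse. This is the patching argument of [DK, section 7.2], which we recall.

Cut a given form along the spheres $r=\lambda^{1/2}$. To the outer piece apply the coclosed right inverse for the trivial connection. To the inner pieces apply the scale invariant right inverse of $d_B^-$. Multiply the results by cutoff functions which equal 1 on the respective pieces and vanish for $r\le\lambda^{3/4}$, respectively $r\ge\lambda^{1/4}$. These can be chosen with gradients tending to zero in $L^4$. The error then tends to zero in operator norm.

By lemma 2.3.5 and the implicit function theorem we obtain $\tilde A=A'+a_0+a_1$ with $F^-_{\tilde A}=c\in\mathcal K$. Both $a_1$ and $c$ are $O(\lambda^2)$ with all $t$-derivatives, and $d^*a_1=0$ outside the balls of radius $\lambda^{1/4}$. By elliptic regularity
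$$\Gamma_\lambda(t)=\lambda^{-2}\big(c,\pi_JF^+_{\tilde A}(o)\big)\in\mathcal K\oplus\mathcal P_J^+$$
is bounded with all derivatives.

We compute its limit. Along a subsequence, $\lambda^{-2}\tilde A$ converges away from the $x_i$ to a form $\alpha$ with $d^-\alpha\in\mathcal K$ and $\alpha-\sum t_i\chi b\in L^3$. A linear form on $\mathcal K\oplus\mathcal P_J^+$ consists of an element $\gamma\in\mathcal K$ and a linear form on $\mathcal P_J^+$. Composed with $\pi_J$, the latter is a self dual distribution $s$ supported at $o$. By Hodge theory there is a unique anti self dual distribution $\psi$ with harmonic part $\gamma$ and $d^*(\psi+s)=0$. Away from $o$ it is smooth and closed. Stokes' theorem and (2.2.2) give
$$\langle\gamma,d^-\alpha\rangle+\langle s,d\alpha\rangle=-4\pi^2\sum t_i\psi(y_i).$$
So $\Gamma_\lambda(t)\to\sum t_ie(y_i)$ in $C^1$, where $e(y)$ is the vector on which $(\gamma,s)$ takes the value $-4\pi^2\psi(y)$.

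The vectors $e(y)$, with $y$ over any nonempty open subset of $M\setminus o$, span $\mathcal K\oplus\mathcal P_J^+$. Indeed, if $\psi$ vanishes on such a set, it is supported at $o$ by unique continuation. Then $\psi+s$ annihilates all closed formal power series at $o$. Lemma 3.1.1(iii) gives $s=0$, and hence $\psi=0$ and $\gamma=0$. By the remark on $SO(3)$ in section 2.2, the positive hull of these vectors is also the whole space.

Apply lemma 3.1.3, using disjoint open sets. We get $N\ge\dim\mathcal P_J^+$ points $y_i$ and numbers $t_i^0>0$ such that the $e(y_i)$ span and $\sum t_i^0e(y_i)=(0,P)$. For small $\lambda$ there is therefore a $t$ near $t^0$ at which $\Gamma_\lambda$ equals $(0,P)$ and is a submersion.

The connection $\tilde A$ is then self dual, and hence smooth in a suitable gauge [DK, section 4.4]. Its curvature has a zero of type $J$ by lemma 3.1.1. In particular the curvature is invertible somewhere, so $\tilde A$ is irreducible. The image of $d_{\tilde A}^-$ together with $\mathcal K$ spans $L^2$. This image contains $\mathcal K$, since $d^-_{\tilde A}\partial_t\tilde A=\partial_tc$. So $d^-_{\tilde A}$ is onto. ∎

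Let $(g,A)$ be regular and let $Z\subset M$ be finite. We say that $F_A^\sigma$ has *controlled zeros* on $Z$ if the following two conditions hold.

(a) At each point of $Z$ we have $F_A^\sigma=O(r^3)$, and the cubic term is invertible somewhere.

(b) There is a deformation with $g_p=g$ near $Z$ for which $p\mapsto(\pi_2F^\sigma_{A_p}(x))_{x\in Z}$ is a submersion at 0.

Condition (b) does not depend on the coordinates and frames. The reason is that a $p$-derivative of $F^\sigma$ is closed up to $O(r^3)$, and $\pi_2$ is injective on the 2-jets of such forms.

**Proposition 3.2.2.** *Let $k\ge2$ and let $(g,A)$ be regular. Suppose that at some point $F_A=O(r^3)$ and $F_A^\sigma$ has a zero of type $J\ge k+4$. Then for every $L$ there are regular pairs $(\hat g,\hat A)$ of the same kind, on the same bundle, such that $F^\sigma_{\hat A}$ has controlled zeros on a set of $L$ points. The smooth metric $\hat g$ can be taken arbitrarily $C^k$-close to $g$, and the energy arbitrarily close to that of $A$.*

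*Proof.* Let $cP$ be the cubic term. Fix distinct points $\xi_1,\dots,\xi_L$ on the $x^0$-axis, and a closed ball $D\subset\mathbf R^4$ on which $P$ is invertible. Let $p$ range over the unit ball of a finite dimensional space, to be chosen, of smooth sections of $\operatorname{Hom}(\Lambda^-,\Lambda^+)$ supported in $D$. For small $\rho$ change the metric by
$$\mu(x)=\rho^{k+1}p(x/\rho).$$
This is $O(\rho)$ in $C^k$, and $\|\,|\mu||F_A|\,\|_2=O(\rho^{k+6})$. The implicit function theorem gives a regular solution $\hat A=A+a$ with $d_A^*a=0$ and $\|a\|_{W^{1,2}}=O(\rho^{k+6})$. The same bound holds for the $p$-derivatives.

Let $\hat F^\sigma$ be the $\sigma$-dual part of the new curvature for the new metric. Rescaling its coefficients, put
$$\beta_\rho(\xi)=\rho^{-k-4}(\hat F^\sigma-F_A^\sigma)(\rho\xi).$$
These forms and their $p$-derivatives are bounded in $L^2$. The rescaled elliptic equation for $a$ shows that they are also bounded in $C^\infty_{\rm loc}$. Both $\hat F^\sigma$ and $F_A^\sigma$ are closed for their connections. So every limit $\beta$ is a closed $L^2$-form on $\mathbf R^4$ with
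$$\beta^{-\sigma}=c\,pP,$$
where $p$ is replaced by $p^*$ if $\sigma=+$. This determines $\beta$. Thus $\beta_\rho\to\beta$ with $p$-derivatives, and $\beta$ is linear in $p$.

Let $\vartheta$ be any $(-\sigma)$-dual form with compact support away from the $\xi_i$. Let $T\vartheta\in(\mathcal P_2^\sigma)^L$ consist of the 2-jets at the $\xi_i$ of the closed $L^2$-form $\beta$ with $\beta^{-\sigma}=\vartheta$. The map $T$ is onto, since we may take for $\beta$ the differential of a cut off primitive of the desired polynomials.

The kernel which represents $T$ as an integral is real analytic on the connected set $\mathbf R^4\setminus\{\xi_i\}$. So $T$ is still onto when restricted to forms supported in $D$. Each of these is of the form $c\,pP$. We can therefore choose the space of $p$ so that $p\mapsto T(c\,pP)$ is an isomorphism.

Since the zero has type $J$, the 2-jet of $\rho^{-k-4}F_A^\sigma(\rho\,\cdot)$ at $\xi_i$ is $O(\rho^{J-k-3})$, which tends to zero. So the rescaled map $p\mapsto(\pi_2\hat F^\sigma(\rho\xi_i))_i$ converges in $C^1$ to a linear isomorphism. For small $\rho$ it has a zero at which it is a submersion. By lemma 3.1.1, $\hat F^\sigma$ then vanishes to third order at the points $\rho\xi_i$. Its cubic terms there tend to $cP$, because $P$ does not depend on $x^0$. ∎

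### 3.3 Preparing the gluing points.

Let $(g,A)$ be a regular instanton whose curvature has controlled zeros on $Z$. Fix $z\in Z$, with coordinates and frames at $z$, and fix $J$. Let $\Sigma$ be the space of self dual distributions at $z$ obtained by composing $\pi_J$ with a linear form on $\mathcal P_J^+$. Put
$$\mathcal H=\{a:\ d_A^*a=0,\ d_A^+a\in\Sigma\}.$$
This space contains $H$ and has dimension $d=\dim H+\dim\mathcal P_J^+$. Its elements are smooth away from $z$, and it varies smoothly under deformations which fix the metric near $z$.

**Proposition 3.3.1.** *Let $Z'\subset Z\setminus z$ have more than $d$ points. After an arbitrarily $C^\infty$-small change of $(g,A)$, which fixes the metric near $Z$ and keeps the controlled zeros, the map*
$$\operatorname{ev}:\mathcal H\to\bigoplus_{x\in Z'}(\Lambda^-\otimes\operatorname{ad}\eta)_x,\qquad a\mapsto(d_Aa(x))_x$$
*is injective.*

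*Proof.* Among the admissible pairs in a given open neighbourhood choose one for which the rank of $\operatorname{ev}$ is largest, and call it $(g,A)$. Let $a\in\ker\operatorname{ev}$. We show that $a=0$.

Let $\gamma=(\gamma_x)$ be orthogonal to the image of $\operatorname{ev}$. The functional $\alpha\mapsto\sum\langle\gamma_x,d_A\alpha(x)\rangle$ vanishes on $H$. It also vanishes on exact forms, since $F_A(x)=0$. As $d_A^+$ is onto, there is a self dual distribution $\varphi$ with
$$\langle\varphi,d_A^+\alpha\rangle=\sum\langle\gamma_x,d_A\alpha(x)\rangle.\tag{3.3.2}$$
Away from $Z'$ it is smooth and closed. So (3.3.2) also holds for distributions $\alpha$ which are singular only at $z$. Taking $\alpha\in\mathcal H$ shows that $\varphi$ annihilates $\Sigma$.

Let $(\mu,\alpha)$ satisfy $d_A^+\alpha=\mu F_A$, with $\mu=0$ near $Z$. Suppose first that $\pi_2d_A^-\alpha=0$ on $Z$. By condition (b), $(\mu,\alpha)$ is tangent to a curve of admissible pairs. The rank of $\operatorname{ev}$ is constant along this curve, so $a$ extends to a curve in the kernels. Differentiating gives
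$$d_A^+\dot a+[a\wedge\alpha]^+-\mu\,d_Aa\in\Sigma,\qquad(d_A\dot a+[a\wedge\alpha])(x)=0\quad(x\in Z').$$
Pair the first relation with $\varphi$, and use (3.3.2) and the second. We get
$$\langle\varphi,\mu\,d_Aa\rangle=\langle\varphi,[a\wedge\alpha]\rangle+\Gamma(\alpha),\tag{3.3.3}$$
where $\Gamma$ is a fixed distribution supported on $Z$. The condition on $\pi_2d_A^-\alpha$ consists of finitely many linear equations supported on $Z$. After adding a combination of them to $\Gamma$, (3.3.3) holds without that condition.

Taking $\mu=0$ shows that the right side of (3.3.3) vanishes on $\ker d_A^+$. So for all smooth $\alpha$ it equals $-\langle\psi,d_A^+\alpha\rangle$, for some distribution $\psi$. Thus
$$\langle\varphi,\mu\,d_Aa\rangle+\langle\psi,\mu F_A\rangle=0$$
for all $\mu$ vanishing near $Z$.

Let $O$ be the open set on which $F_A$ is invertible. There we can write $d_Aa=KF_A$, with $K$ an endomorphism of $\operatorname{ad}\eta$. The last identity says that $\psi=-K^*\varphi$ on $O$. For $\alpha$ supported in $O$ we obtain, using that $\varphi$ is closed,
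$$\langle\varphi,[a\wedge\alpha]\rangle=\langle\varphi,Kd_A\alpha\rangle=-\langle\varphi,d_AK\wedge\alpha\rangle .$$
Put $\omega=d_AK+\operatorname{ad}a$, which does not depend on $\gamma$. We have shown that at each point of $O$ every form $\omega\wedge\alpha$ is orthogonal to $\varphi$, for every choice of $\gamma$.

The image of $\operatorname{ev}$ contains a nonzero vector supported at a single $x$ for at most $d$ points $x$. So for some $x\in Z'$ the component $\gamma_x$ can be prescribed freely. By the parametrix for $d_A^+d_A^*$, near $x$ we have
$$\varphi=C\,d(r^{-4}\iota_x\gamma_x)+o(r^{-4}),\qquad C\ne0,$$
where $\iota_x$ is contraction with the radial field. The norm of the leading term is a nonzero constant times $|\gamma_x|r^{-4}$. Hence at each point sufficiently near $x$, the values of the forms $\varphi$ fill $\Lambda^+\otimes\operatorname{ad}\eta$.

By condition (a), $O$ contains such points. So $\omega=0$ on a nonempty open set. The skew part of this equation says that $a$ is exact there. By lemma 3.1.2, $a=d_A\zeta$ on $M\setminus z$, and $\zeta$ grows at most polynomially at $z$.

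Let $\varphi'$ be a smooth self dual form such that $d_A\varphi'$ vanishes to infinite order at $z$. Then
$$\langle d_A^+a,\varphi'\rangle=\langle a,d_A^*\varphi'\rangle=\langle\zeta,d_A^*d_A^*\varphi'\rangle=0 .$$
By lemma 3.1.1(iii), $\pi_J\varphi'$ is arbitrary. So $d_A^+a=0$ and $a\in H$. Now $a$ is smooth, $\zeta$ is bounded, and $\|a\|_2^2=\langle d_A\zeta,a\rangle=0$. ∎

We call $y\in Y$ a *node* if it is a nondegenerate critical point of $f$ with $f(y)=0$ and $\kappa(y)>0$.

**Lemma 3.3.4.** *Let $(g,A)$ be a regular pair of either kind such that $F_A^-$ has controlled zeros on $Z$. Let the $y_i\in Y$ lie over distinct points of $Z$, and let $Z''$ be the set of remaining points of $Z$. In the deformation of condition (b) there are arbitrarily small $p$ for which all $y_i$ are nodes and $\pi_2F^-=0$ on $Z''$. At these parameters the map*
$$p\mapsto\big(f(y_i),\ d_yf(y_i),\ \pi_2F^-|_{Z''}\big)$$
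*is a submersion.*

*Proof.* At $x_i$ use normal coordinates and radially parallel frames adapted to $y_i$. By (b) we may prescribe $\pi_2F^-=0$ on $Z''$, and $\pi_2F^-=S+h$ at $x_i$, with small $S$ and $h$ chosen as follows.

Let $h$ be a homogeneous quadratic element of $\mathcal P_2^-$ whose trace is a nondegenerate quadratic form. Such an $h$ exists, because the traces form a nonzero $SO(4)$-invariant space of harmonic quadratics and hence include all of them. Let $S$ be constant, symmetric, traceless, invertible and much smaller than $h$. Choose its sign so that $\ell(S)\ge0$. Then $\kappa(y_i)>0$ by lemma 2.3.6.

In these frames the equation $d_AF^-=0$ differs from the Euclidean one by terms $O(r^2)\partial F^-+O(r)F^-$. So
$$F^-=S+h+O(|S|r^2)+O(r^3).$$
Let $v\in\mathbf R^3$ be exponential coordinates on the fibre $SO(3)$. Up to terms of third order,
$$f=\operatorname{tr}h(x)+\tfrac12\langle Sv,v\rangle+O(|S|r^2).$$
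So $y_i$ is a node. Finally, $f(y_i)$ and $d_yf(y_i)$ are given by the trace and the skew part of the constant term of $F^-$ and by the trace of its linear term. These are independent linear functions on $\mathcal P_1^-$, which proves the last assertion. ∎

### 3.4 Proof of the main theorem.

We first glue self dual instantons into an anti self dual connection.

**Proposition 3.4.1.** *Let $k\ge2$ and $J\ge k+4$. Every $C^k$-neighbourhood of a metric contains a smooth metric with an irreducible nondegenerate Yang-Mills connection $A_1$ such that:*

*(i) at some point $F_{A_1}=O(r^3)$ and $F_{A_1}^+$ has a zero of type $J$;*

*(ii) the bundle of $A_1$ has $c_2\le3(1-b_1+b^+)-7\dim\mathcal P_J^-$.*

*Proof.* Take the regular instanton of proposition 3.2.1 and let $c_0$ be its Chern number. Put $d=\dim H+\dim\mathcal P_J^+$. By proposition 3.2.2 we may assume that its curvature has controlled zeros on a set $Z$ consisting of a point $z$ and $2d$ groups of $d+1$ points. Injectivity of $\operatorname{ev}$ is an open condition. So by repeated use of proposition 3.3.1 we may assume it for every group.

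For $y$ over $Z\setminus z$ define $e(y)\in\mathcal H^*$ by $e(y)(a)=(d_Aa)(y)$. The vectors $e(y)$ belonging to any one group have positive hull $\mathcal H^*$. The annihilator of $H$ in $\mathcal H^*$ is $\Sigma^*=\mathcal P_J^+$. Choose a complement and write $\mathcal H^*=H^*\oplus\mathcal P_J^+$. Lemma 3.1.3 gives $N\ge d$ points $y_i^0$ and numbers $t_i^0>0$ such that the $e(y_i^0)$ span $\mathcal H^*$ and
$$\sum t_i^0e(y_i^0)=(0,P).$$
By lemma 3.3.4 a further small change makes all $y_i^0$ nodes and keeps $\pi_2F_A(z)=0$. The $e(y_i^0)$ still span, so a small change of $t^0$ restores the last equation.

Apply theorem 2.4.1 to this pair and to the deformation of lemma 3.3.4. The glued bundle has $c_2=c_0-N\le c_0-\dim H$, which gives (ii).

*Existence.* Write $\sum t_ie(y_i^0)=(\beta(t),\zeta(t))$. At $m=0$ and $y=y^0$ consider
$$G_\lambda(p,t)=\big(\partial_t\Psi_\lambda,\ \partial_y\Psi_\lambda,\ \pi_2F^-_{\tilde A}(z),\ \partial_m\Psi_\lambda,\ \zeta(t)\big).$$
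It converges in $C^1$ to a map $G_0$ with $G_0(0,t)=(0,0,0,\beta(t),\zeta(t))$. The first three components of $G_0$ are submersive in $p$ by lemma 3.3.4. The last two are submersive in $t$. Restrict $p$ and $t$ to affine subspaces on which $G_0$ is a local diffeomorphism at $(0,t^0)$.

For $\zeta$ in a small closed ball about $P$ and for small $\lambda$, we can now solve $G_\lambda=(0,0,0,0,\zeta)$ continuously in $\zeta$. As $\lambda\to0$ we have $p\to0$ and $\sum t_ie(y^0_i)\to(0,\zeta)$, uniformly in $\zeta$. By theorem 2.4.1 the resulting connections $\tilde A$ are irreducible and Yang-Mills. By lemma 3.1.1 they have $F^-_{\tilde A}=O(r^3)$ at $z$.

*The zero at $z$.* Take any sequence $\lambda\to0$ along which $\zeta$ converges. By theorem 2.4.1(i), a subsequence of the closed forms $\lambda^{-2}F^+_{\tilde A}$ converges away from the $x_i$, and smoothly near $z$. The limit is a closed form
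$$\varphi=d_A^+\Big(\sum t_i\chi(b+w)+a_\infty\Big),\qquad a_\infty\in W^{1,2}.$$
Near $x_i$ we therefore have $\varphi-t_i\,db\in L^{3/2}$.

For $a\in\mathcal H$ apply Stokes' theorem outside small spheres about the $x_i$. The $L^{3/2}$-remainder contributes nothing along a suitable sequence of radii. So (2.2.2) gives
$$\langle\varphi,d_A^+a\rangle=4\pi^2\sum t_i\,e(y_i^0)(a).$$
This says that $\pi_J\varphi(z)=4\pi^2\zeta$. Hence the continuous maps
$$\zeta\mapsto(4\pi^2\lambda^2)^{-1}\pi_JF^+_{\tilde A}(z)$$
converge uniformly to the identity. By Brouwer's theorem they take the value $P$ for small $\lambda$. Lemma 3.1.1(ii) now gives (i).

*Nondegeneracy.* At these critical points $d_yf(y_i^0)=O(\varepsilon)$. By theorem 2.4.1(ii) the Hessian of $\Psi_\lambda$ is bounded, and
$$\partial_t^2\Psi_\lambda=2\varepsilon\operatorname{diag}(\kappa(y_i^0))+o(\varepsilon),\qquad\partial_t\partial_y\Psi_\lambda=O(\varepsilon).$$
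The block $\partial_y^2\Psi_\lambda$ has an invertible limit, because the $y_i^0$ are nodes. The block $D=\partial_t\partial_m\Psi_\lambda:H\to\mathbf R^N$ has an injective limit, because the $e(y_i^0)$ span.

Suppose that for arbitrarily small $\lambda$ the Hessian has a unit null vector $(\dot m,\dot y,\dot t)$. Its $t$-rows give $\dot m=O(\varepsilon)$. Its $y$-rows then give $\dot y=O(\varepsilon)$, and its $m$-rows give $D^*\dot t=O(\varepsilon)$. Pairing the $t$-rows with $\dot t$, we find
$$2\varepsilon\sum\kappa(y_i^0)\,\dot t_i^2=o(\varepsilon).$$
This is impossible, since $|\dot t|\to1$ and $\kappa(y_i^0)>0$. By theorem 2.4.1(iv) the connection $A_1=\tilde A$ is nondegenerate. ∎

We can now prove the result stated in the introduction.

**Theorem 3.4.2.** *Let $M$ be a closed connected oriented smooth 4-manifold and let $\Theta:(0,\infty)\to\mathbf N$ be any function. There is a residual set of metrics on $M$, in the $C^\infty$-topology, with the following property. For every $SU(2)$-bundle $\eta$ over $M$ and every $\nu\ge1$ there is an $E>\nu$ such that $\eta$ carries more than $\Theta(E)$ gauge inequivalent, irreducible, nondegenerate Yang-Mills connections with energy in $(E-1,E)$ and Morse index at least $\nu$.*

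*Proof.* For a bundle $\eta$ and an integer $\nu\geq1$, let $\mathcal U(\eta,\nu)$ be the set of metrics for which such an $E$ exists. It is open, because irreducible nondegenerate solutions persist under small changes of the metric, with the same index and nearly the same energy. There are countably many pairs $(\eta,\nu)$. So it suffices to show that $\mathcal U(\eta,\nu)$ meets every $C^k$-neighbourhood of every metric, for every $k\geq2$.

Apply proposition 3.4.1 with $J$ so large that the bundle $\eta_1$ of $A_1$ satisfies
$$N':=c_2(\eta)-c_2(\eta_1)\ge\nu .$$
Put
$$E=\mathcal{YM}(A_1)+16\pi^2N'+\tfrac12,\qquad L=N'+\Theta(E).$$
By proposition 3.2.2 we may assume that $F^+_{A_1}$ has controlled zeros on a set of $L$ points. This changes the metric in $C^k$, and the energy, by arbitrarily little.

Now reverse the orientation. Then these are zeros of $F^-$, and each instanton glued in by theorem 2.4.1 raises the original Chern number by one. By lemma 3.3.4 we may assume that there are nodes $y_1^0,\dots,y_L^0$ over distinct points, and a deformation for which $p\mapsto(f(y_j^0),d_yf(y_j^0))_j$ is a submersion at 0. Put $\kappa_j=\kappa(y_j^0)>0$. Choose $p_\lambda=O(\varepsilon)$ with
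$$f(p_\lambda,y_j^0)=-2\varepsilon\kappa_j,\qquad d_yf(p_\lambda,y_j^0)=0\qquad(1\le j\le L).$$

Take any $N'$ of the nodes and apply theorem 2.4.1 to them, with all $t_j^0=1$. Put $p=p_\lambda$, and in local coordinates write $y_j=y_j^0+\sqrt\varepsilon\,v_j$. Near $v=0$, $t=t^0$, the function $\varepsilon^{-1}\Psi_\lambda$ converges in $C^2$ to
$$\sum_j\Big(\kappa_j(t_j^2-2t_j)+\tfrac12t_j\,d_y^2f(y_j^0)(v_j,v_j)\Big).$$
This function has a nondegenerate critical point at $v=0$, $t=t^0$, whose Hessian is positive in the $N'$ directions $t_j$. So for small $\lambda$ theorem 2.4.1 gives an irreducible nondegenerate Yang-Mills connection on $\eta$. Its index is at least $N'\ge\nu$, and its energy lies in $(E-1,E)$.

The metric $g_{p_\lambda}$ is the same for all choices of the $N'$ nodes. Different choices give gauge inequivalent connections, because their energy densities concentrate at different sets of points. The number of choices is
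$$\binom{L}{N'}\ge\Theta(E)+1 .$$
Hence $g_{p_\lambda}\in\mathcal U(\eta,\nu)$ for small $\lambda$. ∎
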